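# The Kervaire differentials have unbounded length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Adams differential on the Kervaire class $h_j^2$ has length greater than $(j-\log_2 j-5)/2$. This disproves the Uniform Doomsday Conjecture of Burklund and Xu. It follows from a computation, at every prime, of the Adams $E_2$ page around the Kervaire classes in a range of filtrations that grows linearly with $j$. We also show that $Sq^0$ is eventually an isomorphism on each line of the $E_2$ page, and that after inverting $Sq^0$ each internal degree has finite total dimension. This answers questions of Palmieri and Hưng.

## 1. Introduction

Let $A$ be the mod $p$ Steenrod algebra, and write $\mathrm{Ext}^{s,t}=\mathrm{Ext}_A^{s,t}(\mathbb F_p,\mathbb F_p)$. Chua [Chu] showed that the $r$-ary Steenrod algebra controls the Adams spectral sequence through the differential $d_r$. The case $r=2$ suffices for the Hopf invariant problem, since $d_2h_j=h_0h_{j-1}^2\ne0$ for all $j\geq4$ [Ad]. We show that no fixed $r$ suffices for the Kervaire invariant problem.

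### What was known

Let $p=2$. The class $h_j^2$ is a permanent cycle for $j\le 6$, the last case being due to Lin, Wang and Xu [LWX]. Hill, Hopkins and Ravenel [HHR] proved that for $j\ge7$ it supports a nonzero differential, of some length $r_j$. The best general lower bound was $r_j\geq5$, due to Burklund and Xu [BX].

A *nontrivial $Sq^0$-family* is a sequence of nonzero classes $a_j$ of positive filtration with $Sq^0a_j=a_{j+1}$. Minami's New Doomsday Conjecture [Mi] says that only finitely many members of such a family survive. Burklund and Xu proposed the following refinement [BX, Conjecture 1.22].

> **Uniform Doomsday Conjecture.** For every nontrivial $Sq^0$-family $\{a_j\}$ there are an integer $r\ge2$, a class $c$ and a $Sq^0$-family $\{y_j\}$ such that $d_r(a_j)=c\,y_j\neq0$ for $j\gg0$.

It holds for $h_j$ by [Ad] and for $h_j^3$ by [BX]. May [M2] recently speculated on an induction that would make $r_j$ independent of $j$.

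The $E_2$ page is known in all degrees for $s\le5$, by Lin [Lin] and Chen [Che]. In arbitrary filtration, Davis [D] showed that $xh_N\neq0$ for fixed $x\ne0$ and large $N$. Palmieri [P] asked whether $(Sq^0)^{-1}\mathrm{Ext}$ is finite dimensional in each bidegree, and whether these dimensions are bounded for fixed $s$. Hưng ([H], see [P]) asked whether the $Sq^0$-nilpotence height on $\mathrm{Ext}^{s,*}$ is bounded.

### Results

Put $C=1+p/2$. Put $q=1$ if $p=2$, and $q=2p-2$ otherwise. Let $\delta(x)$ be the number of base $p$ digits of $x$ if $x>0$, and let $\delta(x)=0$ if $x\le0$. We have the nonzero classes $h_N\in\mathrm{Ext}^{1,qp^N}$ and $b_{N-1}\in\mathrm{Ext}^{2,qp^N}$ [Ad, Liu], where $b_j=h_j^2$ if $p=2$.

**Theorem 1.** *At every prime, $b_j$ survives to $E_{r+1}$ whenever $j+1\ge C(r+3)+\delta(r-1)$. In particular, at $p=2$,*
$$r_j>\tfrac12\,(j-\log_2 j-5)\qquad(j\geq7),$$
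*and the Uniform Doomsday Conjecture is false.*

The class $b_j$ eventually dies for $p\geq5$ and $j\ge1$ [R1], and, according to the preprint [O], for $p=3$ and $j\geq4$. So these differentials also have unbounded length. We do not identify the differentials, and we do not settle Minami's conjecture itself.

Theorem 1 holds because the target groups vanish.

**Theorem 2.** *Let $s\geq0$ and $m\in\mathbb Z$. If $N\geq C(s+1)+\delta(|m|)$, then $(x,y)\mapsto xh_N+yb_{N-1}$ is an isomorphism*
$$\mathrm{Ext}^{s-1,m}\oplus\mathrm{Ext}^{s-2,m}\xrightarrow{\ \cong\ }\mathrm{Ext}^{s,\,m+qp^N}.$$

This follows from two structure theorems. Let $H^{s,d}$ be the cohomology of the Hopf algebra $\mathcal P_*=\mathbb F_p[\xi_1,\xi_2,\dots]$, graded by $|\xi_i|=(p^i-1)/(p-1)$. It is a summand of $\mathrm{Ext}^{s,qd}$, and equals it when $p=2$. Frobenius induces a map $\theta\colon H^{s,d}\to H^{s,pd}$, which is $Sq^0$ when $p=2$ [M1, 11.10].

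**Theorem 3.** *Let $s\geq0$ and $d,N\ge1$.*

1. *The map $\theta\colon H^{s,p^{N-1}d}\to H^{s,p^Nd}$ is an isomorphism if $N\geq Cs$.*
2. *If $N\geq C(s+1)+\delta(|m|)$, multiplication is an isomorphism*
$$\bigoplus_i\mathrm{Ext}^{s-i,m}\otimes H^{i,p^Nd}\longrightarrow\mathrm{Ext}^{s,\,m+qp^Nd}.$$
3. *$H^{s,d}=0$ if $(p-1)d$ has more than $Cs$ nonzero base $p$ digits.*

Put $H^s_\infty(d)=\operatorname{colim}_N H^{s,p^Nd}$, the colimit along $\theta$.

**Theorem 4.** *For $d\geq1$ we have $H_\infty^s(d)=0$ when $s>pd\sqrt{2d}$. Moreover, $H^*_\infty(1)$ is two dimensional, with basis the families $\{h_N\}$ and $\{b_{N-1}\}$.*

The questions of Palmieri and Hưng all have positive answers.

**Corollary 5.** *Let $p=2$ and fix $s\geq1$.*

1. *A class in $\mathrm{Ext}^{s,*}$ killed by some power of $Sq^0$ is killed by $(Sq^0)^{2s-1}$.*
2. *The dimension of $\mathrm{Ext}^{s,t}$ is bounded independently of $t$.*
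3. *Modulo decomposables, $\mathrm{Ext}^{s,*}$ is spanned by finitely many $Sq^0$-families.*

### Method

The proofs use only the representation theory of algebraic groups. Theorem 3 comes from iterating the Hochschild–Serre spectral sequence of a Frobenius kernel. At $p=2$ a single step is the Cartan–Eilenberg spectral sequence used in [BX]. Part (1) is analogous to the generic cohomology theorem of [CPSK].

For Theorem 4 we use a Lang map to pass to the cohomology of triangular matrices with coefficients in a coordinate ring, which we then filter. This is modelled on the method of Bendel, Nakano and Pillen [BNP] for finite groups of Lie type. The filtration is van der Kallen's [K]. The key step is a truncation that does not change the colimit along Frobenius, but makes almost every layer acyclic.

## 2. The group $G$

Let $k=\mathbb F_p$. Modules are rational, and we use the standard facts on induction and cohomology in [J, I.3–I.6].

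Let $G$ be the affine group scheme of invertible lower triangular matrices $(g_{ij})_{i,j\geq0}$ satisfying
$$g_{i+1,j+1}=g_{ij}^p.$$
With $\xi_i=g_{i0}$, its coordinate ring is $k[\xi_0^{\pm1},\xi_1,\dots]$. Matrix multiplication gives Milnor's coproduct $\xi_n\mapsto\sum_j\xi_{n-j}^{p^j}\otimes\xi_j$. Thus $G=\operatorname{Spec}\mathcal P_*\rtimes\mathbb G_m$. If $\omega$ is the character $\xi_0$, then
$$H^{s,d}=H^s(G,\omega^{(p-1)d}).$$
The Frobenius $F\colon G\to G$ raises entries to the $p$th power and induces $\theta$.

Let $W$ be the module of finitely supported row vectors, with $g\cdot v=vg^{-1}$. Its first basis vector spans a submodule $\ell\cong\omega^{-1}$. The equations defining $G$ say that
$$W/\ell\cong F^*W.\tag{2.1}$$

For odd $p$, the Cartan–Eilenberg spectral sequence collapses [R2, 4.4.3]. It identifies $\mathrm{Ext}$ with the cohomology of $\mathcal P_*$ with coefficients in $k[a_0,a_1,\dots]=S^*(W)$, where $a_i$ has bidegree $(1,2p^i-1)$. So, as modules over $H^{*,*}$,
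$$\mathrm{Ext}^{s,t}=\bigoplus_{\substack{0\le c\le s\\ c\equiv t\ (2)}}H^{s-c}\big(G,\;S^c(W)\otimes\omega^{(t+c)/2}\big)\qquad(p\text{ odd}).\tag{2.2}$$

## 3. Proof of Theorem 3

We work in the bounded below derived category of $G$-modules. Write $R\Gamma$ for derived invariants, and $\mathcal H^s(X)$ for the cohomology modules of a complex $X$.

Let $F_*$ be the derived right adjoint of $F^*$, and let $K=\ker F$. For a module $M$, the module $\mathcal H^j(F_*M)$ is $H^j(K,M)$, regarded as a module over $G/K\cong G$. Adjunction and the tensor identity give
$$R\Gamma(X\otimes\omega^{p^Nu})\simeq R\Gamma(F_*^NX\otimes\omega^u).\tag{3.1}$$

We use strict polynomial functors with finite dimensional values [FS], extended to infinite dimensional spaces by filtered colimits. A homogeneous such functor has finite length.

A *basic module of type $(c,n)$* is a module presented as $M=L(W)\otimes\ell^n$, where $L$ is a simple strict polynomial functor of degree $c\geq0$ and $n\in\mathbb Z$. Put
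$$w(M)=c+n,\qquad \psi(M)=c+\delta(n),\qquad\phi(M)=\psi(M)+\delta(-w(M)).$$
The trivial module $k$ is the basic module of type $(0,0)$. It is the only one with $\phi=0$.

**Lemma 3.1.** *Let $M$ be basic. Then $\mathcal H^j(F_*M)$ has a finite filtration whose quotients are basic modules $M'$ with the following properties.*

(a) *$p\,w(M')\geq w(M)$, and the inequality is strict if $M=k$ and $j\geq1$.*

(b) *$\psi(M')\le\psi(M)+Cj-1$, unless $\psi(M)=j=0$, in which case $\psi(M')=0$.*

*Proof.* Write $M=L(W)\otimes\ell^n$, with $L$ of degree $c$. For a finite dimensional space $V$, let $E(V)$ be the Frobenius kernel of the vector group $\operatorname{Hom}(V,k)\subset GL(k\oplus V)$. Its coordinate ring is $S^*(V)/(x^p:x\in V)$. The Hochschild complex computing
$$T^j(V)=H^j\big(E(V),L(k\oplus V)\big)$$
is a complex of strict polynomial functors of $V$. Hence $T^j=\bigoplus_{c'}T^j_{c'}$, with $T^j_{c'}$ homogeneous of degree $c'$.

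By [J, I.4.27], $H^j(E(V),k)$ is $S^jV$ if $p=2$, and is $\bigoplus_{a+2b=j}\Lambda^aV\otimes S^b(V^{(1)})$ if $p$ is odd. Its degree is at most $pj/2$, and it has no constant part if $j\geq1$. The module $L(k\oplus V)$ has a natural finite filtration by trivial $E(V)$-modules of degree at most $c$ in $V$. Therefore $T^j_{c'}=0$ for $c'>c+pj/2$.

The stabilizer of the line $k\subset k\oplus V$ normalizes $E(V)$, so it acts on $T^j(V)$. Scalars act with weight $c$, so $GL(k)$ acts on $T^j_{c'}(V)$ with weight $c-c'$. The unipotent radical acts trivially on the quotients of the filtration by this weight.

Apply this to the span $W_r$ of the first $r+1$ basis vectors of $W$, with the line $\ell$. The group $K$ is the inverse limit of its images $E(W_r/\ell)\rtimes\mu_p$ in $GL(W_r)$. Take $\mu_p$-invariants and pass to the colimit over $r$. We find that $H^j(K,M)$ has a finite $G$-filtration with quotients
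$$T^j_{c'}(W/\ell)\otimes\ell^{\,n+c-c'},\qquad p\mid n+c-c'.$$
By (2.1), such a quotient is $F^*\big(T^j_{c'}(W)\otimes\ell^{n'}\big)$, where $pn'=n+c-c'$. Taking composition series of the functors $T^j_{c'}$, we filter $\mathcal H^j(F_*M)$ by basic modules of types $(c',n')$ with
$$c'+pn'=c+n,\qquad 0\le c'\le c+pj/2.$$
Then $p\,w(M')=w(M)+(p-1)c'$, which gives (a). For (b) there are three cases.

*Case 1: $c'=c-a$ with $a\geq1$.* Here $pn'=n+a$, so $\delta(n')\le\delta(n)+a-1$. Thus $\psi(M')\le\psi(M)-1$.

*Case 2: $c'\geq c$ and $j\geq1$.* Here $\delta(n')\le\delta(n)$. Thus $\psi(M')\le\psi(M)+pj/2\le\psi(M)+Cj-1$.

*Case 3: $c'=c$ and $j=0$.* If such a quotient occurs, we use a different filtration. The functor $T^0_c$ is a nonzero subfunctor of $L$, so it equals $L$. That is, $E(V)$ fixes $L(V)\subset L(k\oplus V)$.

Let $e_{ab}$ be the matrix units of $\mathfrak{gl}(k\oplus V)$, where the index $0$ refers to $k$. For $i\geq1$, the element $e_{0i}$ kills $L(V)$. So do $e_{i0}$ and $e_{00}$, because $L(V)$ has degree zero in the summand $k$. Hence $e_{ii}=e_{00}+[e_{i0},e_{0i}]$ kills $L(V)$, and all weights of $L$ are divisible by $p$. So $L$ is the Frobenius twist of a simple functor $L_1$ [J, II.3.16], and $L(W)=F^*L_1(W)$.

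Now $p\mid n$, and $\mathcal H^0(F_*M)=L_1(W)\otimes\ell^{n/p}$ is itself basic, of type $(c/p,n/p)$. It satisfies (a) and (b). ∎

By (a), we have $\delta(-w(M'))\le\delta(-w(M))$, strictly if $w(M)<0$. If $\psi(M)=0$ and $M\neq k$, then $w(M)<0$. Combining this with (b) gives
$$\phi(M')\le\phi(M)+Cj-1\qquad\text{unless }M=k\text{ and }j=0.\tag{3.2}$$

For a complex $X$, let $\overline X$ be the cone of the counit $\varepsilon_X\colon R\Gamma(X)\otimes k\to X$. If $I$ is an injective resolution of $X$, then $\overline X=I/I^G$. So $X\mapsto\overline X$ is a triangulated functor that preserves lower bounds on degrees. Also $\overline k=0$, since $H^*(G,k)=k$.

Let $Z=\tau^{\geq1}F_*k$. This is the cone of the unit $k\to F_*k$.

**Lemma 3.2.** *Let $M$ be basic and $N\geq0$.*

(a) *If $w(M)>0$, then $\mathcal H^s(F_*^NM)=0$ for $Cs+\phi(M)\le N$.*

(b) *If $N\geq1$, then $\mathcal H^s(F_*^{N-1}Z)=0$ for $Cs\le N$.*

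(c) *$\mathcal H^s(F_*^N\overline M)=0$ for $C(s+1)+\phi(M)\le N$.*

*Proof.* Filter $F_*M$ by its truncations, and refine by Lemma 3.1. The layers are shifts $M'[-j]$. Only the finitely many layers with $j\le s$ can contribute in degree $s$.

(a) Induct on $N$. For $N=0$ the hypothesis forces $s<0$. For $N\geq1$, each layer has $w(M')>0$, and $C(s-j)+\phi(M')\le N-1$ by (3.2). So $\mathcal H^{s-j}(F_*^{N-1}M')=0$.

(b) The layers $M'[-j]$ of $Z$ have $w(M')>0$ and $\phi(M')\le Cj-1$. Apply (a).

(c) We may assume $M\neq k$. Induct on $N$; again $N=0$ forces $s<0$. The counit of $F_*M$ factors as
$$R\Gamma(M)\otimes k\longrightarrow R\Gamma(M)\otimes F_*k\xrightarrow{\ F_*\varepsilon_M\ }F_*M.$$
The octahedral axiom gives a triangle
$$\overline{F_*M}\longrightarrow F_*\overline M\longrightarrow R\Gamma(M)\otimes Z[1].$$
Apply $F_*^{N-1}$. The third term has no cohomology in degrees $\le s$, by (b). The first has layers $F_*^{N-1}\overline{M'}[-j]$, with $C(s-j+1)+\phi(M')\le N-1$ by (3.2). By induction these have no cohomology in degree $s$. ∎

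*Proof of Theorem 3.* Put $u=(p-1)d$.

(1) By (3.1), the cone of the map of complexes inducing $\theta$ is
$$R\Gamma(Z\otimes\omega^{p^{N-1}u})\simeq R\Gamma(F_*^{N-1}Z\otimes\omega^u).$$
It has no cohomology in degrees $\le s$, by Lemma 3.2(b).

(2) Tensor $\varepsilon_M$ with $\omega^{p^Nu}$ and apply $R\Gamma$. This gives the cup product
$$R\Gamma(M)\otimes R\Gamma(\omega^{p^Nu})\longrightarrow R\Gamma(M\otimes\omega^{p^Nu}),$$
whose cone is $R\Gamma(F_*^N\overline M\otimes\omega^u)$.

For $p=2$, take $M=\omega^m$. Then $\phi(M)=\delta(|m|)$, so by Lemma 3.2(c) the cone has no cohomology in degrees $\le s$.

For odd $p$, use (2.2) and take $M=S^c(W)\otimes\omega^{(m+c)/2}$. This has a finite filtration by basic modules of type $(c,-(m+c)/2)$. They satisfy $\phi\le c+\delta(|m|)$. Since $C(s-c+1)+c\le C(s+1)$, the cone has no cohomology in degrees $\le s-c$, as required.

(3) Let $z(t)$ be the number of nonzero digits of $t\geq0$. We claim that if $M$ is basic with $w(M)\geq0$, then
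$$H^s(G,M\otimes\omega^t)\neq0\quad\Longrightarrow\quad z(t)\le Cs+\psi(M).$$
Taking $M=k$ will finish the proof.

Induct on $t$, the case $t=0$ being trivial. Write $t=pt'+a$ with $0\le a<p$, and apply Lemma 3.1 to $M\otimes\omega^a$. By (3.1), some layer $M'[-j]$ has $H^{s-j}(G,M'\otimes\omega^{t'})\neq0$. We have $p\,w(M')\geq-a$, so $w(M')\geq0$.

Since $\psi(M\otimes\omega^a)\le\psi(M)$, we have $\psi(M')\le\psi(M)+Cj$. This inequality is strict when $a\neq0$. The only case to check is $\psi(M\otimes\omega^a)=j=0$. There $M=\ell^n$ with $0\le n\le a$ and $p\mid n-a$, so $n=a$ and $\psi(M)=1>\psi(M')$. The claim now follows from the inductive hypothesis $z(t')\le C(s-j)+\psi(M')$. ∎

## 4. Modules over triangular matrices

In this section and the next we extend scalars to $k=\overline{\mathbb F}_p$.

Let $B_N\subset GL_N$ be the group of lower triangular matrices. For a weight $\mu\in\mathbb Z^N$, let $k_\mu$ be the corresponding character. Put
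$$\sigma_i(\mu)=\mu_1+\dots+\mu_i,\qquad\sigma_0(\mu)=0.$$
Write $\beta\geq\mu$ if $\sigma_i(\beta)\geq\sigma_i(\mu)$ for all $i$, with equality for $i=N$. The roots of $B_N$ are negative for this order.

Let $s_i$ exchange entries $i$ and $i+1$. Let $\Pi_i\supset B_N$ be the corresponding minimal parabolic subgroup, and let $\operatorname{ind}_i$ be induction from $B_N$ to $\Pi_i$.

We use the following results of van der Kallen [K]; see [SK] for a recent account. There are nonzero finite dimensional $B_N$-modules $Q(\mu)\subset P(\mu)$ for $\mu\in\mathbb Z^N$, the *minimal relative Schubert modules* and the *dual Joseph modules*, with these properties.

* **(V1)** If $\mu$ is weakly decreasing, then $P(\mu)=k_\mu$. If $\mu_i\geq\mu_{i+1}$, then $P(s_i\mu)=\operatorname{ind}_iP(\mu)$. The socle of $P(\mu)$ is $k_\mu$.
* **(V2)** The $B_N$-modules form a highest weight category with standard objects $P(-\mu)^*$ and costandard objects $Q(\mu)$. In particular, $\mathrm{Ext}^*_{B_N}(P(-\nu)^*,Q(\mu))=0$ for $\nu\neq\mu$.
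* **(V3)** Let $B_N\times B_N$ act on $k[B_N]$ by $((a,b)f)(x)=f(a^{-1}xb)$. Then $k[B_N]$ has an exhaustive increasing filtration whose layers are the modules $Q(\mu)\boxtimes P(-\mu)$, each occurring once.

Property (V3) is the usual bimodule filtration of a quasi-hereditary coalgebra, applied to (V2). The results are stated for simply connected semisimple groups. They pass from $SL_N$ to $GL_N$ by decomposing modules according to the weight of the scalars.

Note that by (V1), $P(\mu)$ extends to $\Pi_i$ whenever $\mu_i\le\mu_{i+1}$.

**Lemma 4.1.**

(a) *Every weight $\beta$ of $P(\mu)$ satisfies $\beta\geq\mu$, and $\mu$ has multiplicity one.*

(b) *Every weight $\beta$ of $P(\mu)$ satisfies $\min_{l\le i}\beta_l\geq\min_{l\le i}\mu_l$ for all $i$.*

(c) *If $\mu_i<\mu_{i+1}$, then $R\operatorname{ind}_iQ(\mu)=0$. Moreover, the set of weights of $Q(\mu)$ is stable under $(\beta_i,\beta_{i+1})\mapsto(\beta_{i+1}-1,\beta_i+1)$.*

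*Proof.* (a) The module $P(\mu)$ embeds in the injective hull of $k_\mu$, which has these properties [J, II.4.8].

(b) Induct on the number of pairs $a<b$ with $\mu_a<\mu_b$. If there are none, then $P(\mu)=k_\mu$. Otherwise choose $a$ with $\mu_a<\mu_{a+1}$, so that $P(\mu)=\operatorname{ind}_aP(s_a\mu)$. Each weight $\beta$ of $P(\mu)$ lies on the segment from $\beta'$ to $s_a\beta'$, for some weight $\beta'$ of $P(s_a\mu)$. For $i\neq a$ this gives
$$\min_{l\le i}\beta_l\geq\min_{l\le i}\beta'_l\geq\min_{l\le i}(s_a\mu)_l=\min_{l\le i}\mu_l.$$
The case $i=a$ follows from the case $i=a+1$, because $\mu_a<\mu_{a+1}$.

(c) Suppose that $X=R\operatorname{ind}_iQ(\mu)$ is nonzero. Let $\mathcal H^j(X)$ be its lowest nonzero cohomology module, and choose a simple $\Pi_i$-submodule $S$ of it. The highest weight $\nu$ of $S$ satisfies $\nu_i\geq\nu_{i+1}$, so $\nu\neq\mu$.

The module $P(-\nu)^*$ extends to $\Pi_i$ and has $B_N$-head $k_\nu$. So any simple $\Pi_i$-quotient of it has highest weight $\nu$, and is isomorphic to $S$. Hence
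$$0\neq\mathrm{Ext}^j_{\Pi_i}(P(-\nu)^*,X)=\mathrm{Ext}^j_{B_N}(P(-\nu)^*,Q(\mu)),$$
contradicting (V2).

For the last assertion, let $\chi(\beta)$ be the Euler character of $R\operatorname{ind}_ik_\beta$. The stated involution changes the sign of $\chi(\beta)$, and the $\chi(\beta)$ with $\beta_i\geq\beta_{i+1}$ are linearly independent. Since $X$ has Euler character zero, the weight multiplicities of $Q(\mu)$ are invariant under the involution. ∎

Define the *truncation* of a $B_N$-module $M$ to be the sum of weight spaces
$$M^{\le}=\bigoplus_{\beta\,:\ \sigma_l(\beta)\le l\text{ for all }l}M_\beta .$$
It is a submodule, because the roots of $B_N$ are negative. The functor $M\mapsto M^{\le}$ is exact.

## 5. Proof of Theorem 4

Fix $d\geq1$.

### Step 1: a Lang map

Let $\widetilde B_N$ be the lower triangular subgroup of $GL_{N+1}$, with rows and columns numbered $0,\dots,N$. Let $e_0,\dots,e_N$ be the standard basis of its weights.

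For a lower triangular matrix $g$, let $g'$ be obtained by deleting the last row and column, and $g''$ by deleting the first. These are homomorphisms $\widetilde B_N\to B_N$. So $\widetilde B_N$ acts on the variety $B_N$ by
$$g\cdot x=g''\,x\,F(g')^{-1}.$$
The stabilizer of $1$ is
$$G_N=\{g: g''=F(g')\}=\operatorname{Spec}k[\xi_0^{\pm1},\xi_1,\dots,\xi_N].$$

Given $x$ and the first column of $g$, the equation $g''=xF(g')$ determines the other columns of $g$ recursively. So the orbit map has a section, and $\widetilde B_N/G_N\cong B_N$. This quotient is affine, so induction from $G_N$ to $\widetilde B_N$ is exact.

The character $\lambda=(p-1)d\,e_N$ restricts to $\omega^{(p-1)p^Nd}$ on $G_N$. Shapiro's lemma and the tensor identity give
$$H^*\big(\widetilde B_N,\;k[B_N]\otimes k_\lambda\big)\cong H^*\big(G_N,\;\omega^{(p-1)p^Nd}\big).\tag{5.1}$$
The isomorphism is restriction to $G_N$ followed by evaluation at $1$.

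### Step 2: truncation

Deleting the first row and column gives maps $\widetilde B_{N+1}\to\widetilde B_N$ and $B_{N+1}\to B_N$. These respect the actions, the base points and the character $\lambda$. The induced map $G_{N+1}\to G_N$ is given by $\xi_i\mapsto\xi_i^p$.

So (5.1) is an isomorphism of directed systems. The colimit of the right side is $H^*_\infty(d)\otimes k$, since each Hochschild cochain of $G$ involves only finitely many $\xi_i$.

Form $k[B_N]^{\le}$ using the first factor of $B_N\times B_N$. The map $k[B_N]\to k[B_{N+1}]$ sends weight $\beta$ for this factor to weight $(0,\beta)$. After $a$ such maps, the truncation condition on $\beta$ becomes $\sigma_l(\beta)\le l+a$ for all $l$. So the maps preserve the truncations, and every function eventually lands in one. The truncated and untruncated Hochschild complexes therefore have the same colimit, and
$$H^*_\infty(d)\otimes k=\operatorname{colim}_N H^*\big(\widetilde B_N,\;k[B_N]^{\le}\otimes k_\lambda\big).\tag{5.2}$$

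By (V3) and the exactness of truncation, the coefficient module in (5.2) has an exhaustive filtration with layers
$$M_\mu=Q(\mu)^{\le}\otimes P(-\mu)\otimes k_\lambda,\qquad\mu\in\mathbb Z^N.$$
Here $g$ acts on the first factor through $g''$, and on the second through $F(g')$.

### Step 3: the layers

Call $\mu$ *strict* if it consists of zeros followed by a strictly increasing sequence of positive integers with sum $d$.

**Proposition 5.1.** *If $H^s(\widetilde B_N,M_\mu)\neq0$, then $\mu$ is strict and $s\le pd\sqrt{2d}$.*

*Proof.* Some weight $\nu$ of $M_\mu$ has $H^s(\widetilde B_N,k_\nu)\neq0$. By [J, II.4.10],
$$-\nu=\sum_{i=0}^{N-1}c_i(e_i-e_{i+1}),\qquad c_i\geq0,\qquad\sum_i c_i\geq s.$$
By Lemma 4.1(a), we can write $\nu=(0,\beta)-p(\alpha,0)+\lambda$ with $\beta\geq\mu\geq\alpha$. Put $\gamma_i=\sigma_i(\mu)$. The entries of $\nu$ sum to zero, so $\gamma_N=d$. Taking partial sums gives
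$$0\le c_i=p\,\sigma_{i+1}(\alpha)-\sigma_i(\beta)\le p\gamma_{i+1}-\gamma_i.\tag{5.3}$$
Since $\gamma_0=0$, all $\gamma_i$ are nonnegative. So the first nonzero entry $\mu_a$ of $\mu$ is positive.

Suppose that $\mu$ is not strict. Then there is an $i$ with $a\le i\le N-1$ and
$$0<\mu_a<\dots<\mu_i\geq\mu_{i+1}.$$
Let $\Pi\supset\widetilde B_N$ be the minimal parabolic subgroup with its $2\times2$ block in rows $i-1$ and $i$.

As $i\le N-1$, the character $\lambda$ extends to $\Pi$. The map $g\mapsto g'$ extends to a homomorphism $\Pi\to\Pi_i$, because it renumbers the rows $0,\dots,N-1$ as $1,\dots,N$. Also $P(-\mu)$ extends to $\Pi_i$, because $\mu_i\geq\mu_{i+1}$. So the factor $P(-\mu)\otimes k_\lambda$ of $M_\mu$ extends to $\Pi$.

We claim that the other factor satisfies
$$R\operatorname{ind}_{\widetilde B_N}^{\Pi}Q(\mu)^{\le}=0.\tag{5.4}$$
This derived induction is the cohomology of a vector bundle on $\Pi/\widetilde B_N=\mathbb P^1$. The bundle depends only on the restriction of the module to the Borel subgroup $B^\circ$ of the $SL_2$ in rows $i-1$ and $i$.

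*Case $i=1$.* By Lemma 4.1(b), every weight $\beta$ of $Q(\mu)$ has $\beta_1\geq\mu_1\geq1$. So every weight of $Q(\mu)^{\le}$ has $\beta_1=1$. The unipotent radical of $B^\circ$ acts trivially, since $g''$ ignores column $0$. The bundle is therefore a sum of copies of $\mathcal O(-1)$, and has no cohomology.

*Case $i\geq2$.* Here $\mu_{i-1}<\mu_i$. By Lemma 4.1(c), the bundle attached to the whole of $Q(\mu)$ has no cohomology. It suffices to show that $Q(\mu)^{\le}$ is a $B^\circ$-summand of $Q(\mu)$.

By Lemma 4.1(b), every weight $\beta$ of $Q(\mu)$ has $\beta_{i-1}\geq0$. By the symmetry in Lemma 4.1(c), every weight therefore has $\beta_i\geq1$. So for these weights, the condition $\sigma_{i-1}(\beta)\le i-1$ follows from the condition $\sigma_i(\beta)\le i$. Thus $Q(\mu)^{\le}$ is defined by conditions on the $\sigma_l$ with $l\neq i-1$ alone. The action of $B^\circ$ preserves each of these $\sigma_l$. Hence $Q(\mu)^{\le}$ is a $B^\circ$-summand, and (5.4) is proved.

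By the tensor identity, $R\operatorname{ind}_{\widetilde B_N}^\Pi M_\mu=0$. So $H^*(\widetilde B_N,M_\mu)=0$, a contradiction. Hence $\mu$ is strict.

If $\mu$ has $n$ nonzero entries, then $n(n+1)/2\le d$ and $\sum_{i=1}^N\gamma_i\le nd$. Summing (5.3) gives
$$s\le(p-1)\sum_{i=1}^N\gamma_i+d\le pnd\le pd\sqrt{2d}.\qquad∎$$

### Step 4: conclusion

Cohomology commutes with increasing unions. So Proposition 5.1 and (5.2) give $H^s_\infty(d)=0$ for $s>pd\sqrt{2d}$.

Now let $d=1$ and $N\geq2$. The only strict weight is $\mu=(0,\dots,0,1)$. By (V1), $P(-\mu)=k_{-\mu}$. By Lemma 4.1, the weights $\beta$ of $Q(\mu)$ have nonnegative entries with sum $1$ and $\beta_N\geq1$, so $Q(\mu)=k_\mu$. Thus $M_\mu$ is the character
$$e_N-pe_{N-1}+(p-1)e_N=-p(e_{N-1}-e_N).$$

This is a multiple of a simple root. In this weight, the Hochschild complex of the unipotent radical involves only the coordinate of that root. Hence $H^*(\widetilde B_N,M_\mu)$ is the weight $p$ part of $H^*(\mathbb G_a,k)$. By [J, I.4.27], this is one dimensional in degrees $1$ and $2$, and zero otherwise.

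By (5.2), $H^s_\infty(1)$ vanishes for $s\neq1,2$, and has dimension at most one for $s=1,2$. The classes $h_N$ and $b_{N-1}$ are nonzero and satisfy $\theta h_N=h_{N+1}$ and $\theta b_{N-1}=b_N$. So they give a basis. ∎

**Remark.** Proposition 5.1 fails without the truncation. For $p=2$, $d=1$ and $N=2$, the group (5.1) contains the nonzero class $h_0^4$.

## 6. Proofs of the remaining results

*Proof of Theorem 2.* By Theorem 3(1), $H^{i,p^N}=H^i_\infty(1)$ for $i\le s$. Now combine Theorem 4 with Theorem 3(2) for $d=1$. ∎

*Proof of Theorem 1.* Let $2\le r'\le r$. The differential $d_{r'}(b_j)$ lies in a subquotient of $\mathrm{Ext}^{r'+2,\;r'-1+qp^{j+1}}$. By Theorem 2 with $N=j+1$, this group is
$$\mathrm{Ext}^{r'+1,\,r'-1}\oplus\mathrm{Ext}^{r',\,r'-1}.$$
It vanishes, because $\mathrm{Ext}^{s,t}=0$ for $t<s$. A class in filtration $2$ cannot be hit. So $b_j$ survives to $E_{r+1}$.

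At $p=2$ the hypothesis reads $j\geq2r+5+\lceil\log_2r\rceil$. Therefore
$$j<2r_j+5+\lceil\log_2r_j\rceil .$$
If $r_j\le j/2$, then $\lceil\log_2r_j\rceil\le\log_2j$, and the stated bound follows. If $r_j>j/2$, the bound is trivial.

Finally, $\{h_j^2\}$ is a nontrivial $Sq^0$-family, and for each fixed $r$ we have $d_r(h_j^2)=0$ for all large $j$. This contradicts the Uniform Doomsday Conjecture. ∎

*Proof of Corollary 5.* By Theorem 3(1), $Sq^0$ is an isomorphism on $\mathrm{Ext}^{s,t}$ whenever $2^{2s-1}\mid t$. This proves (1).

For (2) and (3), induct on $s$. Suppose $\mathrm{Ext}^{s,t}\neq0$. By Theorem 3(3), the binary expansion of $t$ has at most $2s$ ones.

If two of these ones are separated by at least $2s+2$ consecutive zeros, then $t=m+2^Nd$ with $m,d>0$ and $N\geq2s+2+\delta(m)$. Theorem 3(2) gives
$$\mathrm{Ext}^{s,t}=\bigoplus_{0<i<s}\mathrm{Ext}^{s-i,m}\otimes\mathrm{Ext}^{i,2^Nd}.$$
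This group consists of decomposables, and its dimension is bounded by induction.

Otherwise the odd part of $t$ lies in a finite set depending only on $s$. By Theorem 3(1), all of these groups are obtained from finitely many of them by iterating the isomorphism $Sq^0$. ∎

The Kervaire family is not an isolated counterexample.

**Corollary 6.** *Let $p=2$, and suppose some nontrivial $Sq^0$-family lies in the internal degrees $2^Nd$. Then the Uniform Doomsday Conjecture fails for some nontrivial family in the internal degrees $2^Nd$, $N\gg0$.*

*Proof.* By Theorem 4 there is a largest $s$ with $H^s_\infty(d)\neq0$. Represent a nonzero element of this group by a family $a_N\in\mathrm{Ext}^{s,2^Nd}$. For fixed $r$ and large $N$, Theorem 3 shows that $d_r(a_N)$ lies in a subquotient of
$$\bigoplus_{i\le s}\mathrm{Ext}^{s+r-i,\,r-1}\otimes H^i_\infty(d)=0.\qquad∎$$
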